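# The higher Chevalley restriction conjecture, $E_8$, and the Schottky problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For commuting $d$-tuples in a reductive Lie algebra, we determine when restriction of invariants to a Cartan subalgebra is surjective ($d\ge4$) and when it is injective ($d\ge5$). It is surjective exactly when there is no factor $E_8$, and injective exactly when all simple factors have type $A$ or $C$. Thus both halves of the Chen–Ngô conjecture are false. The $E_8$ obstruction is an explicit polynomial of degree 16. Its theta series is a single vector-valued Siegel modular form that cuts out the Jacobian locus, up to other components, in every genus.

## 1. Introduction

Let $G$ be a connected complex reductive group with Lie algebra $\mathfrak g$, maximal torus $T$, Cartan subalgebra $\mathfrak t$ and Weyl group $W$. Let $\mathfrak C^d(\mathfrak g)\subset\mathfrak g^d$ be the scheme defined by $[x_i,x_j]=0$. Restriction gives
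$$\Phi_d:\ \mathbb C[\mathfrak C^d(\mathfrak g)]^G\longrightarrow \mathbb C[\mathfrak t^d]^W .$$

This is $H_0$ of the derived Harish-Chandra homomorphism of Berest, Felder, Patotski, Ramadoss and Willwacher [BFPRW] for a $d$-dimensional abelian Lie algebra. They conjectured that the derived map is a quasi-isomorphism for $d=2$. Chen and Ngô [CN1, Conjecture 3.1] conjectured that $\Phi_d$ is an isomorphism for every $d$.

By Hunziker [Hu], $\mathfrak t^d/W$ is the normalization of $(\mathfrak C^d/\!/G)_{\rm red}$. So $\Phi_d$ is injective if and only if $\mathfrak C^d/\!/G$ is reduced, and surjective if and only if $(\mathfrak C^d/\!/G)_{\rm red}$ is normal.

### Previous results

For $d=2$, surjectivity is due to Joseph [Jo]. Li, Nadler and Yun [LNY] deduced bijectivity from a form of Bezrukavnikov's equivalence, and a preprint of Sempliner and Yang [SY] proves that $\mathfrak C^2$ itself is normal.

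For arbitrary $d$, bijectivity holds in type $A$ [Va, Do] and type $C$ [CN2]. Surjectivity holds in the classical types and in $G_2$ [Hu].

### New results

**Theorem A.**

1. *For $d\ge4$, the map $\Phi_d$ is surjective if and only if $\mathfrak g$ has no factor of type $E_8$.*
2. *For $d\ge5$, it is injective if and only if every simple factor of $\mathfrak g$ has type $A$ or $C$. Injectivity fails already for $d=3$ in type $G_2$, and for $d=4$ in types $B_n$ ($n\ge3$) and $F_4$.*

Let $\Lambda\subset\mathbb R^8$ be the $E_8$ lattice in standard coordinates. The map $J$ with $Je_k=e_{k+4}$ and $Je_{k+4}=-e_k$ for $k\le4$ makes $\Lambda$ a free $\mathbb Z[i]$-module of rank 4. Let $\delta$ be the complex determinant with respect to a $\mathbb Z[i]$-basis. It is an $\mathbb R$-multilinear form on $\mathbb R^8$, and we extend it multilinearly to $\mathfrak t=\mathbb R^8\otimes\mathbb C$. Put
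$$p(x_1,x_2,x_3,x_4)=\sum_{w\in W}\delta(wx_1,wx_2,wx_3,wx_4)^4 .$$

**Theorem B.** *The polynomial $p$ is not the restriction of an $E_8$-invariant polynomial on $\mathfrak e_8^4$. For $d\ge4$, the component of the $E_8$-character variety of $\mathbb Z^d$ given by the image of $T^d$ is not normal.*

The second statement answers Sikora's question [Si, Problem 2.3] negatively.

For $\tau$ in the Siegel upper half-space $\mathcal H_g$ and $u_1,\dots,u_4\in\mathbb C^g$, define
$$\Theta_p(\tau;u)=\sum_{\mu\in\Lambda^g}p(\mu u_1,\dots,\mu u_4)\,\exp\Big(\pi i\sum_{j,k}\tau_{jk}(\mu_j,\mu_k)\Big),$$
where $\mu v=\sum_jv_j\mu_j$. Since $p$ is pluriharmonic, $\Theta_p$ is a modular form for $Sp_{2g}(\mathbb Z)$ of weight $(8,8,8,8,4,\dots,4)$ [Fr].

**Theorem C.** *For every $g\ge4$, the form $\Theta_p$ vanishes on all Jacobians. The closure of the Jacobian locus is an irreducible component of its zero locus in $\mathcal A_g$.*

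For $g=4$ this is Schottky's equation. The first explicit weak solution of the classical Schottky problem in all genera, due to Farkas, Grushevsky and Salvati Manni [FGS], uses polynomials of degree $2^{3\cdot2^{g-4}+1}$ in theta constants. Theorem C uses one theta series of level one, with the same coefficient polynomial in every genus. For scalar forms, Codogni and Shepherd-Barron [CS] proved that no such stable equation exists.

### Conflicts with the literature, and what remains open

Theorem B contradicts the surjectivity asserted for all $G$ and $d$ in [Ka], and the extension theorem for tensors of arbitrary order in [Me, Theorem 1.1]. Theorem A(2) contradicts the reducedness asserted for orthogonal groups in [SXX]. The counterexamples below are proved directly and can be checked by hand.

The nilpotents in Theorem A(2) correspond, by Schur–Weyl duality, to the nonzero "glueball powers" of [CDSW, EK, Et]. A failure of restriction for super-commuting tuples in $\mathfrak{so}_7$ appears in [Ch]; see also [LLC]. The main new contributions are Theorems A(1), B and C.

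I do not decide surjectivity for $E_8$ with $d=3$, or injectivity in the remaining cases with $d=3,4$.

### Two reductions

The map $\Phi_d$ is the tensor product of the maps for the centre and the simple factors, so we may assume $\mathfrak g$ is simple. It is also a retract of $\Phi_{d+1}$, so any failure persists as $d$ grows. Since $G$ is reductive, the image of $\Phi_d$ is the image of $\mathbb C[\mathfrak g^d]^G$.

## 2. The polynomial $p$

In §§2–3, $\mathfrak g=\mathfrak e_8$. We identify $\mathfrak g$ with $\mathfrak g^*$ by the invariant form for which roots have $(\alpha,\alpha)=2$.

Let $\mathcal P$ be the space of homogeneous polynomials of degree 16 on $\mathfrak t^4$ that are invariant under $W\times SL_4$ and harmonic in $x_1$. By $SL_4$-invariance, they have degree 4 in each variable and are pluriharmonic. The function $\delta^4$ is holomorphic for the complex structure $J$, so $p\in\mathcal P$.

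**Lemma 2.1.** *If the Gram matrix $A$ of $\beta_1,\dots,\beta_4\in\Lambda$ is the Cartan matrix of $D_4$, then $p(\beta_1,\dots,\beta_4)\ge0$. The inequality is strict for at least one such quadruple.*

*Proof.* We claim that $\delta(\beta)^4\in\{0,1,16\}$. Since $\Lambda$ is unimodular,
$$|\delta(\beta)|^2=\det(A+iB),$$
where $B_{jk}=(\beta_j,J\beta_k)$ is integral and skew, and $A+iB$ is positive semidefinite.

Write the eigenvalues of $iA^{-1}B$ as $\pm b_1,\pm b_2$, with $0\le b_j\le1$. Then
$$|\delta(\beta)|^2=4(1-b_1^2)(1-b_2^2),\qquad |\operatorname{Pf}B|=2b_1b_2 .$$
Since $\delta(\beta)\in\mathbb Z[i]$, it is enough to exclude $|\delta(\beta)|^2=2$.

If $\operatorname{Pf}B\ne0$, then $|\delta(\beta)|^2\le4(1-b_1b_2)^2\le1$.

If $\operatorname{Pf}B=0$, choose a basis of $\mathbb Z^4$ whose first two vectors span a lattice $L\subset\ker B$. Then
$$|\delta(\beta)|^2=4-m^2\det(A|_L)$$
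for an integer $m$. An even binary lattice has determinant $0$ or $3$ modulo 4, so this is not 2.

Applying the claim to every $w\beta$ gives $p(\beta)\ge0$. For the standard $D_4$ in the span of $e_1,\dots,e_4$, the term $w=1$ is nonzero. ∎

## 3. The obstruction in type $E_8$

Choose a compact form $\mathfrak k$ with $\mathfrak t_{\mathbb R}\subset i\mathfrak k$, and an orthonormal basis $X_k$ of $i\mathfrak k$. The operators $\operatorname{ad}X_k$ are Hermitian. The Casimir $\sum X_k^2$ acts on $V(\lambda)$ by $(\lambda,\lambda+2\rho)$, and on $\mathfrak g$ by 60. Normalize root vectors by $(e_\alpha,e_{-\alpha})=1$.

Identify $\mathbb C[\mathfrak g^4]$ with $S(\mathfrak g\otimes\mathbb C^4)$, and regard $\mathbb C[\mathfrak t^4]=S(\mathfrak t\otimes\mathbb C^4)$ as a subspace. We use the Hermitian product $\langle f,F\rangle=(\bar F(\partial)f)(0)$. Restriction $\operatorname{res}$ is then the orthogonal projection onto this subspace. The Reynolds operator $\operatorname{Av}$ is the orthogonal projection onto $G$-invariants. Both commute with $SL_4$.

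Fix $q\in\mathcal P$ and put
$$\xi=\operatorname{Av}q\in S^4\mathfrak g\otimes E,\qquad E=(S^4\mathfrak g)^{\otimes3}.$$
Let $C_1$ be the Casimir acting on the first factor $S^4\mathfrak g$. We will compute the mean of $C_1$ on $\xi$ and show that no smaller eigenvalue occurs. This forces $\xi$ into a single isotypic component.

**Lemma 3.1.** $\langle C_1\xi,\xi\rangle=144\|\xi\|^2$.

*Proof.* For $u\in\mathfrak{gl}_4$, let $D_k(u)$ be the derivation extending $\operatorname{ad}X_k\otimes u$. Its adjoint is $D_k(u^*)$. For $h,h'\in\mathfrak t$, the tensor
$$\sum_k[X_k,h]\otimes[X_k,h']=-\sum_\alpha(\alpha,h)(\alpha,h')\,e_\alpha\otimes e_{-\alpha}$$
is symmetric. It follows that on $S(\mathfrak t\otimes\mathbb C^4)$,
$$\sum_kD_k(E_{21})D_k(E_{12})=60N_2+\sum_kD_k(E_{11})D_k(E_{22}),\tag{1}$$
where $N_2$ is the degree in the second variable. Indeed, the terms on the left in which both derivations act on the same factor give $60N_2$. The remaining terms agree by the symmetry just noted. Both sides commute with $G$, so (1) also holds on $\xi$.

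The Hermitian form $Q(u,v)=\sum_k\langle D_k(u)\xi,D_k(v)\xi\rangle$ on $\mathfrak{gl}_4$ is $SU_4$-invariant. The identity matrix lies in its kernel, because $\xi$ is $G$-invariant. Hence
$$Q(u,v)=c\big(\operatorname{tr}uv^*-\tfrac14\operatorname{tr}u\,\operatorname{tr}v^*\big)$$
for some $c$. Equation (1) gives $c=240\|\xi\|^2-c/4$, so $c=192\|\xi\|^2$. Finally, $\langle C_1\xi,\xi\rangle=Q(E_{11},E_{11})=3c/4$. ∎

For $x\in\mathfrak t$, write $q_x=q(x,\cdot,\cdot,\cdot)\in E$. If $\alpha$ is a root, $SL_4$-invariance shows that $q_\alpha$ is unchanged when a multiple of $\alpha$ is added to any argument. Thus $q_\alpha\in S(\alpha^\perp\otimes\mathbb C^3)$, where $\alpha^\perp\subset\mathfrak t$. In particular,
$$q_\alpha\text{ is fixed by the root subgroup }SL_2^\alpha.\tag{2}$$
This does not use harmonicity.

**Lemma 3.2.** *Every $G$-map $F:E\to\mathfrak g\otimes\mathfrak g$ kills all the $q_x$.*

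*Proof.* The map $x\mapsto F(q_x)$ is a $W$-equivariant harmonic quartic with values in $(\mathfrak g\otimes\mathfrak g)^T$. Write
$$F(q_x)=u(x)+\sum_\beta\varphi_\beta(x)\,e_\beta\otimes e_{-\beta},\qquad u(x)\in\mathfrak t\otimes\mathfrak t .$$

The stabilizer of a root $\beta$ is $W(E_7)$, whose first two degrees are 2 and 6. So its invariant harmonic quartics on $\mathfrak t$ are the multiples of
$$Z_\beta(x)=10(\beta,x)^4-10(\beta,x)^2(x,x)+(x,x)^2 .$$
At a root $\alpha$ with $(\alpha,\beta)^2=0,1,4$, this takes the values $4,-6,84$ respectively.

We first show that $u=0$. Its skew part is an invariant polynomial 2-form. By Solomon's theorem [So], invariant forms are generated over the invariant polynomials by the differentials of the basic invariants. These invariants have degrees $2,8,\dots$, so a nonzero invariant 2-form has coefficients of degree at least 8. Hence $u$ is symmetric.

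Next, $(u(x),\alpha\otimes\alpha)=c'Z_\alpha(x)$, with $c'$ independent of the root $\alpha$. The quadratic form $u(\beta)$ is invariant under the stabilizer of $\beta$. Its value at $\alpha$ is therefore an affine function of $(\alpha,\beta)^2$. The values $4,-6,84$ do not have this form, so $c'=0$. Since the tensors $\alpha\otimes\alpha$ span $S^2\mathfrak t$, we get $u=0$.

Similarly $\varphi_\beta=cZ_\beta$, with $c$ independent of $\beta$. The orthogonal projection of $F(q_\alpha)$ to $\mathfrak{sl}_2^\alpha\otimes\mathfrak{sl}_2^\alpha$ is therefore
$$84c\,(e_\alpha\otimes e_{-\alpha}+e_{-\alpha}\otimes e_\alpha).$$
By (2) it is $SL_2^\alpha$-invariant. A nonzero invariant has a nonzero $\alpha\otimes\alpha$ component, so $c=0$. ∎

**Lemma 3.3.** *The polynomial $\psi=\operatorname{res}\xi$ satisfies $\psi_\alpha=0$ for every root $\alpha$.*

*Proof.* In Bourbaki's numbering, the fundamental representations have Casimir eigenvalues
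$$96,\ 144,\ 196,\ 300,\ 240,\ 180,\ 120,\ 60 .$$
The eigenvalue is superadditive in the highest weight, and equals 124 on $V(2\omega_8)$. So the irreducible representations with eigenvalue below 144 have highest weights
$$0,\quad\omega_8,\quad\omega_1,\quad\omega_7,\quad2\omega_8 .$$
These are exactly the constituents of
$$\mathfrak g\otimes\mathfrak g=\mathbf 1\oplus\mathbf{248}\oplus\mathbf{3875}\oplus\mathbf{30380}\oplus\mathbf{27000}.$$
The only irreducible representation with eigenvalue 144 is $V(\omega_2)$.

By Lemma 3.2, $q$, and hence $\xi$, has no component of these five types in the factor $E$. Since $\xi$ is invariant and these representations are self-dual, it has none in the first factor either. Lemma 3.1 now implies that $\xi$ is $V(\omega_2)$-isotypic in the first factor.

The representation $V(\omega_2)$ has no nonzero vector fixed by the symmetric subgroup $SL_2^\alpha\cdot E_7$. Indeed, by the Cartan–Helgason theorem [He, Ch. V, Theorem 4.1], the highest weight of a representation with such a vector vanishes on the black nodes of the Satake diagram. For this pair, of type EIX, the black nodes are $2,3,4,5$.

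Let $\gamma\in S^4\mathfrak{sl}_2^\alpha$ be the average of $\alpha^4$ over $SU_2^\alpha$. It is fixed by $SL_2^\alpha\cdot E_7$, so it has no $V(\omega_2)$-component. Statement (2) applies to $\psi$, so both $\xi$ and $\psi_\alpha$ are fixed by $SU_2^\alpha$. Therefore
$$4!\,\|\psi_\alpha\|^2=\langle\xi,\alpha^4\otimes\psi_\alpha\rangle=\langle\xi,\gamma\otimes\psi_\alpha\rangle=0 .\qquad∎$$

**Proof of Theorem B.** Let
$$\mathcal P_0=\{q\in\mathcal P:\ q_\alpha=0\text{ for all roots }\alpha\}.$$
The group $W$ has no harmonic invariants on $\mathfrak t$ in degrees $1,\dots,7$. Hence every real $W$-orbit is a spherical 7-design: averaging a polynomial of degree at most 7 over the orbit gives its average over the sphere.

A quartic vanishing on all roots is therefore orthogonal on the sphere to all quadratic forms, and so is harmonic. With Lemma 3.3, this gives
$$\operatorname{res}\operatorname{Av}(\mathcal P)\subset\mathcal P_0 .$$

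Let $p_*$ be the component of $p$ orthogonal to $\mathcal P_0$. By Lemma 2.1, $p_*\ne0$. On the other hand,
$$\|\operatorname{Av}p_*\|^2=\langle\operatorname{res}\operatorname{Av}p_*,p_*\rangle=0.\tag{3}$$
If $p=\operatorname{res}F$ with $F$ invariant, then
$$\|p_*\|^2=\langle F,p_*\rangle=\langle F,\operatorname{Av}p_*\rangle=0,$$
a contradiction.

For the group statement, $T^d/W$ is the normalization of the component in question [Si, Theorem 2.1]. Choose $f\in\mathbb C[T^d]^W$ such that $f\circ\exp$ agrees with $p$ through order 16. If the component were normal, $f$ would extend to some $F\in\mathbb C[G^d]^G$. The degree 16 term of $F\circ\exp$ would then restrict to $p$. ∎

**Remark 3.4.** Triality identifies $\mathcal P$ with the line of $W$-invariant harmonic polynomials of degree 8; see [CL, §5.4]. Thus $p_*=p$, and $\operatorname{Av}p=0$. This identification is used only to state Theorem C with the explicit polynomial $p$. Without it, §6 applies verbatim to $p_*$, which agrees with $p$ on quadruples of roots.

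## 4. Surjectivity for $F_4$, $E_6$ and $E_7$

In view of [Hu] and Theorem B, these three cases complete Theorem A(1). The proof works for every $d$. It uses algebras of matrix-valued covariants, a multivariable form of Kirillov's family algebras.

Let $\theta$ be the highest short root and $V=V(\theta)$. This representation is self-dual, and its nonzero weights form the orbit $W\theta$. For a weight $\nu$ and $x\in\mathfrak t^d$, write $\nu(x)\in\mathbb C^d$ for the vector of values.

Let $a:\mathfrak g^d\to\operatorname{End}V$ be a $G$-equivariant polynomial map. For $x\in\mathfrak t^d$, the operator $a(x)$ commutes with $T$, so it acts on the highest weight line by a scalar $a_\theta(x)$. These functions form a graded subalgebra
$$\mathcal F\subset\mathbb C[\mathfrak t^d]^{W_\theta}$$
containing the coordinates of $\theta(x)$. Equivalently, $\mathcal F$ consists of the values at $(v_\theta,v_{-\theta})$ of covariant bilinear forms on $V$.

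**It suffices to prove that $\mathcal F=\mathbb C[\mathfrak t^d]^{W_\theta}$.** Indeed, the invariant $\operatorname{tr}_V(x_j\,a(x))$ restricts to
$$|W_\theta|^{-1}\sum_{w\in W}w\big(\theta(x_j)\,a_\theta\big),$$
because the zero weight contributes nothing. The orbit $W\theta$ spans $\mathfrak t^*$. So these sums span all invariants of positive degree once $a_\theta$ can be any $W_\theta$-invariant.

We use two elementary facts.

* The invariants of $S_m$ permuting vectors $z_1,\dots,z_m\in\mathbb C^d$ are generated by the power sums $\sum_if(z_i)$. Those of $W(B_m)$ are generated by the power sums with $f$ even [We, Hu].
* If $s$ is a multiple of $\theta(x)$, Taylor's formula writes $f(v)$ as a $\mathbb C[s]$-linear combination of derivatives of $f$ at $v+s$. We may therefore remove such shifts from the arguments of the arbitrary polynomials below.

For a polynomial $f$ on $\mathbb C^d$, we write $f(x)$ for the operator obtained in a given representation by fixing an order in each monomial.

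### Type $E_6$

Here $V=\mathfrak g$ and $W_\theta=S_6$. The covariant bilinear form $\operatorname{tr}_{\mathbf{27}}(f(x)yy')$ gives the element
$$\sum_{(\nu,\theta)=1}f(\nu(x))\in\mathcal F .$$
The six weights in this sum are $\theta/2+w_i$, where the $w_i$ are the weights of the standard representation of $A_5$. So $\mathcal F$ contains all power sums, as required.

### Type $F_4$

Here $V$ is the traceless Albert algebra. In standard coordinates $\theta=e_1$, and $W_\theta=W(B_3)$ acts on $e_2,e_3,e_4$. Let $L_y$ be Jordan multiplication by $y$ followed by projection to $V$. Evaluate $\operatorname{tr}_V(f(x)L_yL_{y'})$ at $(v_\theta,v_{-\theta})$.

Only the weights $0$, $\theta$ and $\frac12(1,\pm1,\pm1,\pm1)$ contribute. The first two give elements of $\mathbb C[\theta(x)]$. The last eight have the same coefficient, by symmetry. This coefficient is nonzero, since multiplication between the off-diagonal Peirce spaces is Clifford multiplication for $Spin_8$.

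With $z_i=e_i(x)$, it follows that $\sum_\pm f(\pm z_2\pm z_3\pm z_4)\in\mathcal F$. So for every linear form $\ell$, the algebra $\mathcal F$ contains the homogeneous components of $\prod_{i=2}^4\cosh\ell(z_i)$, and hence those of its logarithm. Every positive even Taylor coefficient of $\log\cosh$ is nonzero. Thus $\mathcal F$ contains all even power sums.

### Type $E_7$

Here $V=\mathfrak g$ and $W_\theta=W(D_6)$. Choose an orthonormal basis $e_1,\dots,e_6$ of $\theta^\perp$ with the following properties:

* the weights of $\mathbf{56}$ with $(\nu,\theta)=1$ are $\theta/2\pm e_i$;
* the roots with $(\beta,\theta)=1$ are $\beta_\epsilon=\frac12(\theta+\sum\epsilon_ie_i)$, where $\epsilon_i=\pm1$ and $\prod\epsilon_i=1$.

Put $z_i=e_i(x)$. The $W(D_6)$-invariants in the $z_i$ decompose as $B\oplus M$. Here $B$ is the ring of $W(B_6)$-invariants, and $M$ is spanned by
$$[f_1,\dots,f_6]=\sum_{\sigma\in S_6}\prod_if_{\sigma(i)}(z_i),\qquad f_i\text{ odd and homogeneous}.$$
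As in type $E_6$, the forms $\operatorname{tr}_{\mathbf{56}}(f(x)yy')$ show that $B\subset\mathcal F$.

Now consider the covariant bilinear form
$$\sum_{j,k}\operatorname{tr}_{\mathbf{56}}\!\big(f(x)\,y\,(\varphi(\operatorname{ad}x)X_j)\,X_k\big)\ \operatorname{tr}_{\mathbf{56}}\!\big(f'(x)\,X_kX_j\,y'\big),$$
where $X_j$ is an orthonormal basis of $\mathfrak g$ and $f,f',\varphi$ are arbitrary polynomials. Evaluate it at $(e_\theta,e_{-\theta})$, using dual weight bases in the sums.

The terms in which a summation vector lies in $\mathfrak t$ involve only $\theta$, the weights $\theta/2\pm e_i$, and their inner products. Their sum is $W(B_6)$-invariant, so it belongs to $\mathcal F$.

The other terms correspond to decompositions $\theta=\beta_\epsilon+\gamma$ into two roots. In both traces, the contributing weights are those with $(\nu,\theta)=(\nu,\beta_\epsilon)=1$, namely $\theta/2+\epsilon_ie_i$. They are the highest weights of six copies of the standard representation of the $\mathfrak{sl}_3$ with simple roots $\beta_\epsilon,\gamma$. In each copy, the two products of root vectors are $E_{13}E_{32}E_{21}=E_{11}$ and $E_{12}E_{23}E_{31}=E_{11}$.

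After removing shifts and rescaling $\varphi$, we obtain
$$\sum_{\prod\epsilon_i=1}\varphi\Big(\sum_i\epsilon_iz_i\Big)\Big(\sum_if(\epsilon_iz_i)\Big)\Big(\sum_if'(\epsilon_iz_i)\Big)\in\mathcal F .$$
Take $\varphi=\ell^4$ with $\ell$ linear, and take $f,f'$ odd. Modulo $B$, this expression equals $32[\ell,\ell,\ell,\ell,f,f']$. The next lemma therefore finishes the proof.

**Lemma 4.1.** *The $B$-module $M$ is generated by the symbols with at most two nonlinear entries.*

*Proof.* Let $M_m$ be spanned by the symbols with at most $m$ nonlinear entries. Fix $m\ge3$ and put $k=6-m$. We show that $M_m\subset BM_{m-1}$.

Let $U$ be the space of linear forms on $\mathbb C^d$, and put $N(U)=\bigoplus_{j\ge3,\ j\text{ odd}}S^jU$. Let $a$ be even of positive degree. Multiplying $[\ell,\dots,\ell,f_2,\dots,f_m]$ by $\sum_ia(z_i)$ shows that
$$[\ell,\dots,\ell,a\ell,f_2,\dots,f_m]\in BM_{m-1}.$$
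So it suffices to show that the tensors $\ell^k\otimes(a\ell)f_2\cdots f_m$ span $S^kU\otimes S^mN(U)$.

Otherwise there is a nonzero $GL(U)$-map from this space to a Schur module $S_\lambda U$ that kills them. Fix $\ell\ne0$. The map is nonzero on $\ell^k\otimes S^mN(U)$, and there it factors through
$$\ell^k\otimes S^mN(U/\ell).$$
The unipotent radical of the stabilizer of $\mathbb C\ell$ acts trivially on this last space. Its invariants in $S_\lambda U$ are $\ell^{\lambda_1}\otimes S_{(\lambda_2,\dots)}(U/\ell)$. Hence $\lambda_2\le\lambda_1=k\le3$, and $S_{(\lambda_2,\dots)}$ occurs in $S^mN$.

By Pieri's rule, the only constituent of $N^{\otimes m}$ with first row at most 3 is the rectangle $(3^m)$. It occurs once, in $(S^3)^{\otimes m}$. Its highest weight vector is the cube of a determinant, which is alternating in the $m$ factors. So it does not occur in $S^mN$, a contradiction. ∎

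## 5. Nilpotents: proof of Theorem A(2)

Types $A$ and $C$ are covered by [Va, Do, CN2]. Let $I$ be the ideal generated by the coordinates of the commutators, and let
$$\Gamma_k=\det\big((x_i,x_j)\big)_{i,j\le k}.$$
If $k>\operatorname{rank}\mathfrak g$, then $\Gamma_k$ vanishes on $\mathfrak t^k$.

**Lemma 5.1.** *For $\mathfrak{so}_n$ and $3\le k\le n-3$, we have $\Gamma_k\notin I$.*

*Proof.* Take $N\ge\max(n,2k)$ and consider the restriction
$$r:\mathbb C[\mathfrak{so}_N^k]^{O_N}\to\mathbb C[\mathfrak{so}_n^k]^{O_n}.$$
We claim that $r$ is injective on the $GL_k$-isotypic component of type $(2^k)$, which contains $\Gamma_k$. By Schur–Weyl duality, it suffices to consider multilinear invariants of $2k$ skew matrices.

By the first and second fundamental theorems for orthogonal groups [We], the kernel of $r$ on these invariants is spanned by the following expressions. Choose disjoint sets $U,U'$, each consisting of $n+1$ of the $4k$ matrix indices. Contract the remaining indices in fixed pairs. Then take the alternating sum over all bijective contractions of $U$ with $U'$.

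The fixed contractions join the indices in $U\cup U'$ by $n+1$ nonempty chains of matrices. At least $2(n+1)-2k\ge8$ of these chains consist of a single matrix. Each has type $UU$, $U'U'$ or $UU'$, so three have the same type.

The expression is symmetric in these three matrices. Exchanging two of type $UU$ permutes $U$ evenly, and likewise for $U'U'$. Exchanging two of type $UU'$ gives one transposition in $U$ and one in $U'$. The Specht module of shape $(2^k)$ has no nonzero $S_3$-invariant vector, which proves the claim.

The $O_n$-invariants in $I$ are spanned by the functions $\operatorname{tr}([x_i,x_j]c(x))$, with $c$ a covariant. By the first fundamental theorem, they lift to the commutator ideal for $\mathfrak{so}_N$. If $\Gamma_k\in I$, the claim would put $\Gamma_k$ in that ideal too. But $\Gamma_k$ is nonzero on $k$-tuples in a Cartan subalgebra of $\mathfrak{so}_N$. ∎

Thus injectivity fails for $(\mathfrak{so}_7,\ d=4)$ and for $(\mathfrak{so}_8,\ d=5)$.

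**Lemma 5.2.** *In type $G_2$, we have $\Gamma_3\notin I$.*

*Proof.* As in [EK], we use Kostant's subspaces $A_j\subset\bigwedge^j\mathfrak g$ of tensors killed by the bracket of any two factors. The module $A_2=V(3\omega_1)$ is irreducible, where $V(\omega_1)$ has dimension 7. Its Casimir eigenvalue is twice that of $\mathfrak g$, so $\Omega=\sum_k\operatorname{ad}X_k\otimes\operatorname{ad}X_k$ vanishes on $A_2$. Also $A_3\ne0$, because the three highest root vectors commute.

Regard the orthogonal projector $\Pi$ onto $A_3$ as an invariant tensor in $A_3\otimes A_3\subset\mathfrak g^{\otimes6}$. Brackets within either triple kill it. A bracket between the two triples gives an element of $(\mathfrak g\otimes A_2\otimes A_2)^G$.

This space is one-dimensional, since $3\omega_1$ has exactly one nonzero Dynkin label. It is spanned by the tensor giving the action of $\mathfrak g$ on $A_2$. The pairing of our element with that tensor is a multiple of
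$$\operatorname{tr}\big((\Omega_{12}+\Omega_{13})\Pi\big)=0 .$$

So every bracket kills $\Pi$, and evaluation on $\Pi$ kills the multilinear part of $I$ in six variables. On the minor $\det((x_i,x_{3+j}))_{i,j\le3}$ it gives a nonzero multiple of $\dim A_3$. Hence this minor is not in $I$. The $3\times3$ minors of a symmetric matrix span an irreducible $GL_6$-module, and $I$ is $GL_6$-stable. Therefore $\Gamma_3\notin I$. ∎

Types $B_n$ ($n\ge3$) and $F_4$ have a Levi subalgebra of type $B_3$. Types $D_n$ ($n\ge4$) and $E_n$ have one of type $D_4$. It remains to show that non-reducedness passes from a Levi subalgebra $\mathfrak l$ to $\mathfrak g$.

Choose $z\in\mathfrak t$ with centralizer $L$. By Luna's slice theorem [Lu], there is a saturated affine neighbourhood $\mathfrak l^\circ$ of $z$ such that $\mathfrak l^\circ/\!/L\to\mathfrak g/\!/G$ is étale and
$$G\times^L\mathfrak l^\circ\cong\mathfrak g\times_{\mathfrak g/\!/G}\mathfrak l^\circ/\!/L .$$
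For $x_1\in\mathfrak l^\circ$, the operator $\operatorname{ad}x_1$ is invertible on $\mathfrak g/\mathfrak l$. So the equation $[x_1,x_j]=0$ forces $x_j\in\mathfrak l$, scheme-theoretically.

Base change along the first projection $\mathfrak C^d(\mathfrak g)\to\mathfrak g$, and take invariants. This shows that $\mathfrak C^d(\mathfrak l)/\!/L\to\mathfrak C^d(\mathfrak g)/\!/G$ is étale at $(z,0,\dots,0)$. The source is the product of an affine space and the cone $\mathfrak C^d([\mathfrak l,\mathfrak l])/\!/L$. A nonzero homogeneous nilpotent survives in the local ring at the vertex of this cone. Hence the target is non-reduced. ∎

The weaker spectral data conjecture [CN1, Conjecture 3.2] implies that $\Phi_d$ is injective, so it fails in the same cases.

## 6. The Schottky problem: proof of Theorem C

Again let $G=E_8$. For $z\in\mathfrak t^g$, put
$$\Theta(\tau,z)=\sum_{\mu\in\Lambda^g}\exp\Big(\pi i\sum_{j,k}\tau_{jk}(\mu_j,\mu_k)+2\pi i\sum_j(\mu_j,z_j)\Big).$$

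Let $C$ be a smooth projective curve of genus $g$, with a point $c$ and a local coordinate $s$ at $c$. Choose a line bundle $\kappa$ of degree $g-1$ with $H^0(\kappa)=0$. We use three standard results.

* **(a)** The Picard group of $\operatorname{Bun}_G(C)$ is generated by a line bundle $\mathcal L$. The inverse determinant of cohomology of $\operatorname{ad}E\otimes\kappa$ is $\mathcal L^{60}$ [LS]. Its canonical section $\sigma$ is nonzero exactly where $H^0(\operatorname{ad}E\otimes\kappa)=0$.
* **(b)** Pullback to the affine Grassmannian identifies $H^0(\mathcal L)$ with the $\mathfrak g\otimes\mathcal O(C\setminus c)$-invariant functionals on the basic representation $\mathbb V$ [LS]. By the Verlinde formula [Fal], this space is a line. Let $\eta$ span it.
* **(c)** The zero weight space $\mathbb V^T$ is generated from the vacuum by $\mathfrak t\otimes s^{-1}\mathbb C[s^{-1}]$ [FK].

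**Proposition 6.1.** *If $\tau$ is a period matrix of $C$ and $\Theta(\tau,0)\ne0$, then the Taylor series of $\Theta(\tau,\cdot)$ at $0$ is the restriction of a $G$-invariant formal series on $\mathfrak g^g$.*

*Proof.* Pull $\eta$ back to the abelian variety $A=\Lambda\otimes\operatorname{Jac}C$ of degree zero $T$-bundles. The functional defined by $\eta$ is $T$-invariant, so it is nonzero on $\mathbb V^T$. By (c), $\eta$ is nonzero on the formal family of $T$-bundles with transition functions in $\exp(\mathfrak t\otimes s^{-1}\mathbb C[s^{-1}])$. Hence $\eta|_A\ne0$. Let $D$ be its divisor, which is $W$-invariant.

Let $\vartheta$ be the translate of Riemann's theta function with divisor $\{L:H^0(L\otimes\kappa)\ne0\}$. The divisor of $\sigma|_A$ is that of $\prod_\alpha\vartheta(\alpha(z))$. Since $\sum_\alpha(\alpha,x)^2=60(x,x)$, statement (a) shows that $D$ lies in the principal polarization defined by $\Theta(\tau,\cdot)$.

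Thus $D$ is the translate of $\operatorname{div}\Theta(\tau,\cdot)$ by a unique point $a\in A$. Both divisors are $W$-invariant, so $a\in A^W$. The formula $s_\alpha a=a-\alpha\otimes\alpha(a)$ gives $\alpha(a)=0$ for every root. The roots generate $\Lambda^*=\Lambda$, so $a=0$. Consequently
$$\frac{\eta^{60}}{\sigma}\Big|_A=c_0\,\frac{\Theta(\tau,z)^{60}}{\prod_\alpha\vartheta(\alpha(z))},\qquad c_0\ne0.\tag{4}$$
Indeed, the right side is periodic, and the two sides have the same divisor.

Choose $f_1,\dots,f_g\in\mathbb C((s))$ representing the coordinate basis of $H^1(C,\mathcal O)=\operatorname{Lie}\operatorname{Jac}C$. The transition function $\exp(\sum x_jf_j)$ defines a family of $G$-bundles over each infinitesimal neighbourhood of $0\in\mathfrak g^g$. Conjugating $x$ gives an isomorphic family.

The function $\eta^{60}/\sigma$ is regular at the trivial bundle. It therefore pulls back to a $G$-invariant formal series, whose restriction to $\mathfrak t^g$ is (4).

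The denominator in (4) is also the restriction of an invariant series, namely
$$\vartheta(0)^{-8}\det\nolimits_{\mathfrak g}\vartheta(\operatorname{ad}x_1,\dots,\operatorname{ad}x_g),$$
with any fixed ordering of the monomials. Hence $\Theta^{60}$ is the restriction of an invariant series with nonzero constant term. Taking the appropriate formal 60th root proves the proposition. ∎

### Vanishing on Jacobians

Let $p_u(\mu)=p(\mu u_1,\dots,\mu u_4)$, a polynomial on $\mathfrak t^g$. The Reynolds operator commutes with linear substitutions of the variables. So $\operatorname{Av}p_u=0$ by (3) and Remark 3.4. It follows that $p_u(\partial)$, evaluated at $0$, kills the restriction of every invariant series. By Proposition 6.1,
$$(2\pi i)^{16}\,\Theta_p(\tau;u)=p_u(\partial_z)\Theta(\tau,z)\big|_{z=0}=0$$
at every period matrix with $\Theta(\tau,0)\ne0$.

Such matrices are dense in the Jacobian locus. Indeed, that locus is irreducible and its closure contains the diagonal matrices, where $\Theta(\tau,0)=\prod_jE_4(\tau_{jj})$. Thus $\Theta_p$ vanishes on all Jacobians.

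### Genus four

For $g=4$, the form $\Theta_p$ is scalar of weight 8. Its Fourier coefficient at $D_4$ is positive by Lemma 2.1. The divisor of Schottky's form, which also has weight 8, is reduced and equals the closure of the Jacobian locus [Ig]. So $\Theta_p$ is a nonzero multiple of Schottky's form.

The expansion of Schottky's form in the off-diagonal entries starts in degree 8 [Ig; FGS, §5]. Its leading term is a function of the diagonal entries, not identically zero, times Poincaré's polynomial
$$H_{1234}=X^2Y^2+Y^2Z^2+Z^2X^2-2XYZ(X+Y+Z),$$
where $X=\tau_{12}\tau_{34}$, $Y=\tau_{13}\tau_{24}$ and $Z=\tau_{14}\tau_{23}$.

### The Jacobian locus is a component

We follow the strategy of [FGS] and expand near the diagonal. For a four-element set $S\subset\{1,\dots,g\}$, let $\Theta_S$ be the component of $\Theta_p$ in which $u$ consists of the corresponding coordinate vectors.

The coefficient of $\prod_{a<b}\tau_{ab}^{n_{ab}}$ in $\Theta_S$ is a sum over shells of $\Lambda$ of terms
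$$p\big((\mu_i)_{i\in S}\big)\prod_{a<b}(\mu_a,\mu_b)^{n_{ab}} .$$
Suppose some $i\in S$ has $\sum_bn_{ib}\le3$, where $n_{ba}=n_{ab}$. As a function of $\mu_i$, this term is a harmonic quartic times a polynomial of degree at most 3. Every shell is a 7-design, so the sum vanishes.

Thus $\Theta_S$ has order at least 8, and its terms of order 8 involve only indices in $S$. Its leading term is the genus four term times $\prod_{j\notin S}E_4(\tau_{jj})$. For general diagonal entries, this is a nonzero multiple of $H_S$.

Take an irreducible component of the zero locus that contains the Jacobian locus, and let $\mathcal Z\subset\mathcal H_g$ be its preimage. Form the closure of
$$\{(t,\varepsilon,r):\ r\ne0,\ \operatorname{diag}(t)+r\varepsilon\in\mathcal Z\},$$
where $\varepsilon$ is symmetric with zero diagonal. Its fibre $\mathcal Z_0$ over $r=0$ has pure dimension $\dim\mathcal Z$. Over general $t$, the equations $H_S(\varepsilon)=0$ hold on $\mathcal Z_0$.

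Consider curves degenerating to $\mathbb P^1$ with elliptic tails of periods $t_j$ attached at distinct points $a_j$. Their off-diagonal periods are asymptotic to a common small parameter times $(a_j-a_k)^{-2}$ [Fay, p. 45]. So $\mathcal Z_0$ contains a point at which $t$ is general and every $\varepsilon_{jk}$ with $j\ne k$ is nonzero.

Near this point, for $3\le j<k$, the expression $H_{12jk}$ is a polynomial in $\varepsilon_{jk}$ with nonzero constant term. Its coefficients involve only the first two rows of $\varepsilon$. Hence $t$ and the $2g-3$ entries of these rows determine all other entries up to finitely many choices. Therefore
$$\dim\mathcal Z\le g+(2g-3)=3g-3 .$$
This is the dimension of the Jacobian locus, which completes the proof. ∎
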